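# Random Unitary Matrices from Linear Codes and the Ji–Liu–Song Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ji, Liu and Song conjectured that a constant number of rounds, each a Hadamard transform followed by a diagonal matrix of pseudorandom phases, produces a pseudorandom unitary. We prove the conjecture and determine the number of rounds. Three rounds are necessary and sufficient against adaptive queries. Four are necessary and sufficient when the inverse, transpose and conjugate may also be queried. The underlying statistical bounds hold whenever the phases come from random codewords of a linear code of large dual distance.

## I. Introduction

A Haar-distributed unitary matrix is the standard model of a generic quantum evolution. On $n$ qubits it takes exponentially many parameters to describe, so applications in cryptography, learning and physics replace it by a structured matrix that passes the relevant tests. It is a basic problem to decide how simple such a matrix can be.

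Linear codes supply structured matrices that pass spectral tests. Babadi and Tarokh [1] and Xia and Xiong [15] obtained the Marchenko–Pastur law from randomly chosen codewords, and Chan, Kung and Xiong [2] obtained the semicircle law. In these works the dual distance controls the moments of a codeword, and a count of closed paths does the rest.

In this paper we place the codewords on diagonals, and we allow the test to be an arbitrary quantum query algorithm. We first fix notation.

Let $N=2^n$ with $n\ge2$, index coordinates by $\mathbb F_2^n$, and let $H=N^{-1/2}((-1)^{x\cdot y})$ be the Hadamard matrix. Let $\mathcal C$ be a linear code of length $N$ over a prime field $\mathbb F_q$, with dual distance $d^\perp$. Put $\epsilon(c)=(e^{2\pi\mathrm i c_x/q})_x$. For independent uniform codewords $c_1,\dots,c_r$, define
$$U_r=D_rHD_{r-1}H\cdots HD_1,\qquad D_k=\operatorname{diag}\epsilon(c_k).\tag{1}$$

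A *$t$-query algorithm* acts on $\mathbb C^N$ and a finite-dimensional workspace. It starts from a fixed unit vector and alternates arbitrary unitaries with $t$ queries to a unitary $U$. A *forward query* applies $I$ or $U$, as selected by a control register. A *strong query* applies one of $I,U,U^*,U^T,\overline U$ in the same way. Let $\rho(U)$ be the final density matrix. The *advantage* of the algorithm against a random $U$ is
$$\|\mathbb E\rho(U)-\mathbb E\rho(U_{\rm Haar})\|_1 .$$

Following Ji, Liu and Song [6], an efficiently implementable keyed family is a *pseudorandom unitary* (PRU) if no polynomial-time algorithm with forward queries tells it from a Haar unitary with non-negligible bias. We call it a *strong PRU* if this holds for strong queries.

Security against non-adaptive queries was first achieved in [3], [10]. Ma and Huang then constructed PRUs. One of their results can be summarized as follows.

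**Theorem 1** ([9]). *Let $P$ be a uniform permutation matrix, $D$ a diagonal matrix of uniform cube roots of unity, and $C,C'$ uniform Clifford unitaries, all independent. An algorithm with $t$ queries to $C'PDC$ and its inverse has advantage $O(t^2N^{-1/8})$.*

Other constructions use a parallel Kac walk with a growing number of steps [8], or Feistel permutations between unitary 2-designs [13]. The latter also allows transposes and conjugates.

The candidate proposed in [6] is simpler than these. Given a quantum-secure pseudorandom function $f_k:\mathbb F_2^n\to\mathbb Z_N$, it is
$$(T_{k_r}H)\cdots(T_{k_1}H),\qquad T_k=\operatorname{diag}\big(e^{2\pi\mathrm i f_k(x)/N}\big),\tag{2}$$
with independent keys. Ji, Liu and Song conjectured that (2) is a PRU for some constant $r$. With truly random phases, such products were known to give approximate 2-designs [12], and approximate $t$-designs for small $t$ when $r$ grows in proportion to $t$ [11]. We know of no earlier proof of the conjecture for any constant $r$.

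Our main result is the following. All implied constants in this paper are absolute.

**Theorem 2.** *Assume $q>2t$ and $d^\perp>2t$.*

*(i) If $r\ge3$, every algorithm with $t$ forward queries has advantage $O(t^3/\sqrt N)$ against $U_r$.*

*(ii) If $r\ge4$, every algorithm with $t$ strong queries has advantage $O(t^{11}/\sqrt N)$ against $U_r$.*

*The same bounds hold when the diagonal entries are independent uniform roots of unity of any fixed order greater than $2t$.*

This settles the conjecture, with the exact number of rounds.

**Theorem 3.** *For every quantum-secure pseudorandom function, the family (2) is a PRU if and only if $r\ge3$, and a strong PRU if and only if $r\ge4$.*

Quantum-secure pseudorandom functions exist if quantum-secure one-way functions do [16]. Theorem 2 needs no computational assumption, and suitable codes are easy to find. Take the least $m$ with $q^m\ge N$, and evaluate $\operatorname{Tr}f$ at $N$ points of $\mathbb F_{q^m}$ for all $f$ of degree less than $2t$. By interpolation this code has $d^\perp>2t$, and it has at most $(qN)^{2t}$ words.

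From [2] and [15] we take the codeword model, and the moment computation in Section III resembles theirs: doubled edges give the main term, other closed paths are estimated by counting solutions of linear equations, and repeated indices are treated as a correction. The form of our simulator and the invariance argument that compares it with Haar measure are due to Ma and Huang [9], building on Zhandry's recording of queries [17]. The main new estimate is Lemma 6. It makes precise, in our setting, the principle from physics that highly entangled pairs behave like single bosons [7].

Section II contains the general tools. Section III estimates the moments of $U_4$, showing that it is a $t$-design with small relative error up to the sharp order $t\asymp N^{1/3}$. Section IV proves Theorems 2 and 3. Two technical lemmas are deferred to Section V, and Section VI lists open questions.

## II. Preliminaries

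### A. Outline of the main steps

The *first step*, Lemma 1 below, replaces the diagonal entries by independent uniform points of the unit circle. Let $\Omega$ be the resulting probability space.

Write the diagonals of $D_1,D_2,D_3,D_4$ in $U_4$ as $a,g,h,b$. Then
$$\sqrt N\,(U_4)_{yx}=a_xb_y\sum_{i,j}B_{xy}(i,j)g_ih_j,\qquad B_{xy}(i,j)=\frac{(-1)^{x\cdot i+i\cdot j+j\cdot y}}N.\tag{3}$$
The $N^2$ matrices $B_e$, $e=(x,y)$, are an orthonormal basis for the Frobenius inner product, and each $\sqrt N B_e$ is orthogonal. For $U_3$, with diagonals $a,g,b$,
$$\sqrt N\,(U_3)_{yx}=a_xb_y\gamma_{x+y},\qquad \gamma_s=N^{-1/2}\sum_i(-1)^{s\cdot i}g_i.\tag{4}$$

The *second step* compares these entries with independent Gaussians. We give every polynomial ring the $L^2$ norm of independent standard complex Gaussian variables. Monomials are then orthogonal, and the squared norm of a monomial is the product of the factorials of its exponents. Unitary changes of variables preserve the norm, and multiplication by a variable $v$ is adjoint to $\partial_v$.

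Let $v$ run over a set of variables in which $P$ has degree at most $s$ and each $P_v$ has degree at most $s-1$. Euler's identity and duality give
$$\sum_v\|\partial_vP\|^2\le s\|P\|^2,\qquad \Big\|\sum_v vP_v\Big\|^2\le s\sum_v\|P_v\|^2.\tag{5}$$

Let $\mathcal F$ be the polynomial ring in variables $z_{xy}$ and $w_{xy}$, which stand for $\sqrt N U_{yx}$ and its conjugate. We view a monomial as a bipartite multigraph on two disjoint copies of $\mathbb F_2^n$, with left vertices $x$, right vertices $y$, and edges of colors $z$ and $w$. Its *charge* $\kappa$ assigns to each vertex its $z$-degree minus its $w$-degree.

For $r=4$, define a ring homomorphism $F$ into the polynomials in $g,h,\tilde g,\tilde h$ by
$$Fz_e=\sum_{i,j}B_e(i,j)g_ih_j,\qquad Fw_e=\sum_{i,j}B_e(i,j)\tilde g_i\tilde h_j .$$
For $r=3$ we use only the variables $z$, and put $Fz_{xy}=\gamma_{x+y}$.

Let $\Pi$ project onto the monomials with no repeated index, that is, of degree at most one in each pair $(g_i,\tilde g_i)$ and in each pair $(h_j,\tilde h_j)$. For a monomial $m$ of charge $\kappa$, put
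$$\widehat Fm=\Big(\prod_xa_x^{\kappa(x)}\prod_yb_y^{\kappa(y)}\Big)\otimes Fm,\qquad J=\Pi\widehat F,$$
where the first factor lies in $L^2$ of the phases $a,b$. Different charges thus have orthogonal images. Setting $\tilde g=\overline g$ and $\tilde h=\overline h$ turns the monomials retained by $\Pi$ into distinct characters. We therefore regard $J$ as a map into $L^2(\Omega)$, with no change of norm.

The *last step* is to follow a query algorithm inside a subspace of $\mathcal F$ on which $\widehat F$ is almost isometric.

We often use Schur's test: a matrix with absolute row sums at most $R$ and absolute column sums at most $R'$ has norm at most $\sqrt{RR'}$.

### B. Two reduction lemmas

**Lemma 1.** *Under the hypotheses of Theorem 2, every polynomial of total degree at most $2t$ in the entries of $U_r$ and $\overline{U_r}$ has the same expectation as for independent uniform phases.*

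*Proof.* Let $m\in\mathbb Z^N$ with $\sum|m_x|\le2t$. The expectation of $\prod_x\epsilon(c)_x^{m_x}$ is $1$ if $m\bmod q\in\mathcal C^\perp$, and $0$ otherwise. Since $d^\perp>2t$ and $q>2t$, the first case means $m=0$. Uniform phases, and uniform roots of unity of order greater than $2t$, have the same moments. Apply this to each of the independent diagonals. ∎

The entries of $\rho(U_r)$ are such polynomials, so from now on the phases are uniform.

Form the matrices $Z_{yx}=z_{xy}/\sqrt N$ and $W_{yx}=w_{xy}/\sqrt N$. They act on $\mathbb C^N\otimes\mathcal F$ by multiplication. For a fixed unitary $G$, the substitution $Z\mapsto GZ$, $W\mapsto\overline GW$ is a unitary operator $\Gamma_G$ on $\mathcal F$ that fixes $1$.

Call a family of operators $S_O$, indexed by the query types $O$, *covariant* if conjugation by $\Gamma_G$ changes $S_O$ as the substitution $U\mapsto GU$ changes $O$:
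$$S_U\mapsto GS_U,\quad S_{U^*}\mapsto S_{U^*}G^*,\quad S_{U^T}\mapsto S_{U^T}G^T,\quad S_{\overline U}\mapsto\overline GS_{\overline U}.$$

**Lemma 2.** *Let $\mathcal G\subset\mathcal F$ be spanned by monomials and contain $1$. Suppose that*
$$\big|\|\widehat FP\|^2-\|P\|^2\big|\le\beta\|P\|^2\qquad(P\in\mathcal G,\ \deg P\le t).$$
*For each permitted query type $O\ne I$, let $S_O$ act on $\mathbb C^N\otimes\mathcal F$ and $V_O$ on $\mathbb C^N\otimes\mathcal G$, both raising degrees by at most one. Suppose that $(S_O)$ is covariant and that, on vectors of degree less than $t$ in the respective domains,*
$$\|S_O\|\le1+\alpha,\qquad\|V_O-S_O\|\le\alpha,\qquad\|JV_O-OJ\|\le\alpha .$$
*Then every $t$-query algorithm has advantage $O(t\alpha+\beta)$.*

*Proof.* We may assume $t\alpha,\beta\le1$. Put $S_I=V_I=I$. Run the algorithm with $S_O$, or with $V_O$, in place of $O$, starting with the polynomial $1$ in the extra register. Call the final vectors $\psi^S$ and $\psi^V$. Let $\phi$ be the true final vector, viewed as a function on $\Omega$.

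Write $\rho[\cdot]$ for the density matrix obtained by tracing out the extra register, so that $\rho[\phi]=\mathbb E\rho(U)$. Telescoping over the queries gives
$$\|\psi^V\|\le1+O(t\alpha),\qquad\|\psi^S-\psi^V\|+\|\phi-J\psi^V\|=O(t\alpha).$$
Since $\|\phi\|=1$, it follows that
$$\|(I-\Pi)\widehat F\psi^V\|^2=\|\widehat F\psi^V\|^2-\|J\psi^V\|^2=O(t\alpha+\beta).$$
Both $\Pi$ and $\widehat F$ act only on the extra register. Hence
$$\rho[\widehat F\psi^V]=\rho[J\psi^V]+\rho[(I-\Pi)\widehat F\psi^V],\qquad \|\rho[\widehat F\psi^V]-\rho[\psi^V]\|_1\le\beta\|\psi^V\|^2.$$
Together these give $\|\mathbb E\rho(U)-\rho[\psi^S]\|_1=O(t\alpha+\beta)$.

Now fix a unitary $G$. Running the algorithm on $GU$ is another $t$-query algorithm for $U$. By covariance its final vector under $S$ is $\Gamma_G\psi^S$, which has the same reduced density matrix as $\psi^S$. Therefore $\|\mathbb E\rho(GU)-\mathbb E\rho(U)\|_1=O(t\alpha+\beta)$. Average over a Haar-distributed $G$, for which $GU$ is Haar-distributed. ∎

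## III. The $t$-th Moment Estimate

In this section $P$ is a homogeneous polynomial of degree $t$ in the variables $z$, and $P(U)$ denotes its value at $z_{xy}=\sqrt NU_{yx}$.

**Theorem 4.** *Assume $q>2t$ and $d^\perp>2t$. If $12t^3\le N$, then for every such $P$,*
$$\mathbb E|P(U_4)|^2=\big(1+O(t^2/N)\big)\,\mathbb E|P(U_{\rm Haar})|^2 .$$
*If $6N^{1/3}\le t\le\sqrt{N/8}$, there is a $P$ for which the ratio of the two expectations is at least $(4/3)^t$.*

The first assertion says that $U_4$ is a unitary $t$-design with relative error $O(t^2/N)$.

### A. Problem setting up

We use a standard consequence of the Weingarten formula [4]. For $t<N$, the homogeneous polynomials of degree $t$ split into subspaces indexed by the partitions $\lambda$ of $t$. These are orthogonal for both the Gaussian and the Haar measure, and on each of them the ratio of squared norms is $N^t/\prod_{(i,j)\in\lambda}(N+j-i)$. Thus
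$$(1+t/N)^{-t}\|P\|^2\le\mathbb E|P(U_{\rm Haar})|^2\le(1-t/N)^{-t}\|P\|^2.\tag{6}$$
So it is enough to compare $\mathbb E|P(U_4)|^2$ with $\|P\|^2$.

Different charges are orthogonal for both quantities, so we assume that $P$ has a single charge. Monomials in the phases $g,h$ are orthonormal, so (3) gives
$$\|\Pi FP\|^2\le\mathbb E|P(U_4)|^2\le\|FP\|^2.\tag{7}$$

Write $P=\sum_{\mathbf e}p(\mathbf e)z_{e_1}\cdots z_{e_t}$ with $p$ symmetric. Here $\mathbf e$ runs over the tuples of edges with the prescribed multisets of left and right ends, and $\|P\|^2=t!\sum|p(\mathbf e)|^2$. Apply Wick's formula to $g$ and to $h$. The symmetry of $p$ removes one of the two permutations, leaving
$$\|FP\|^2=t!\sum_{\sigma\in S_t}\sum_{\mathbf e,\mathbf f}p(\mathbf e)\overline{p(\mathbf f)}\,\omega_\sigma(\mathbf e,\mathbf f),\tag{8}$$
where
$$\omega_\sigma(\mathbf e,\mathbf f)=\sum_{i_1,\dots,i_t}\prod_{k=1}^t(B_{e_k}B_{f_k}^T)(i_k,i_{\sigma(k)}).$$

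### B. Proof of Theorem 4

We have
$$(B_{xy}B_{x'y'}^T)(i,i')=N^{-1}(-1)^{x\cdot i+x'\cdot i'}\,\mathbf 1[i+i'=y+y'].$$
Each cycle of $\sigma$ therefore describes a closed path with prescribed steps. The path closes only if the $y$-labels on the cycle sum to zero. The sum over its starting point vanishes unless the $x$-labels do too.

Let $\ell=\ell(\sigma)$ be $t$ minus the number of cycles. Then $|\omega_\sigma|\le M_\sigma$, where
$$M_\sigma(\mathbf e,\mathbf f)=N^{-\ell}\,\mathbf 1\Big[\sum_{k\in c}(e_k+f_k)=0\text{ for every cycle }c\text{ of }\sigma\Big].$$
The identity permutation contributes exactly $\|P\|^2$ to (8).

We count the solutions $\mathbf f$ for a given $\mathbf e$. At a fixed point of $\sigma$ we have $f_k=e_k$. On the at most $2\ell$ other positions, $\mathbf f$ uses the same left and right ends as $\mathbf e$, so each $f_k$ has at most $4\ell^2$ values. In each cycle one $f_k$ is determined by the others. Schur's test gives $\|M_\sigma\|\le(4\ell^2/N)^\ell$.

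The number of permutations with a given $\ell$ is the $\ell$-th elementary symmetric function of $1,\dots,t-1$, which is at most $(t^2/2)^\ell/\ell!$. Hence
$$\sum_{\ell(\sigma)=\ell}\|M_\sigma\|\le(2\mathrm e\,t^2\ell/N)^\ell.\tag{9}$$

Next we bound the repeated indices. The part of $FP$ with a repeated $g$-index has squared norm at most the expression (8) with the factor $\sum_{k<k'}\mathbf 1[i_k=i_{k'}]$ inserted in $\omega_\sigma$. Fix $k<k'$.

- If $k,k'$ lie on one cycle, the new condition depends only on the steps of the path. The term is still bounded by $M_\sigma$.
- Otherwise two closed paths share a single free starting point. The term is bounded by $M_{\sigma'}$, where $\sigma'=\sigma\circ(k\,k')$ merges the two cycles.

A permutation has at most $\ell^2$ pairs lying on a common cycle. So each $M_\sigma$ is used at most $2\ell^2$ times for $g$, and by symmetry at most as often for $h$. By (9),
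$$\big|\|FP\|^2-\|P\|^2\big|+\|(I-\Pi)FP\|^2\le\|P\|^2\sum_{\ell=1}^{t-1}(1+4\ell^2)\Big(\frac{2\mathrm e\,t^2\ell}N\Big)^\ell .$$
When $12t^3\le N$, the last bracket is below $1/2$, so the sum is $O(t^2/N)$. With (6) and (7), this proves the first assertion.

For the second, let $X\subset\mathbb F_2^n$ be a subspace of dimension $\lfloor n/2\rfloor$. Let $P$ be the permanent of a $t\times t$ array $(z_{xy})$ with distinct $x\in X$ and distinct $y\in X^\perp$, so that $\|P\|^2=t!$. By (3), the part of $FP$ involving only $g_i$ with $i\in X^\perp$ and $h_j$ with $j\in X$ is
$$t!\,N^{-t}\Big(\sum_{i\in X^\perp}g_i\Big)^t\Big(\sum_{j\in X}h_j\Big)^t .$$
Since $t\le|X|/2$, its square-free terms give
$$\mathbb E|P(U_4)|^2\ge (t!)^6N^{-2t}\binom{|X|}t\binom{|X^\perp|}t\ge(t!)^4(4N)^{-t}.$$
By (6) the Haar expectation is at most $2^tt!$. The ratio is at least $(t^3/(8\mathrm e^3N))^t\ge(4/3)^t$. ∎

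## IV. Proof of Theorems 2 and 3

An extra independent round can be absorbed into the algorithm, by the invariance of Haar measure. So it suffices to prove Theorem 2(i) for $r=3$ and Theorem 2(ii) for $r=4$. We begin with (ii), writing $U=U_4$. We may assume that
$$\beta:=(5t)^{11}/\sqrt N\le1 .$$

### A. Problem setting up

With two colors, the charge no longer reveals all the vertices of a monomial. The following notion is a substitute.

**Definition 1.** Let $K$ be a set of vertices. A monomial is *$K$-anchored* if

1. every non-isolated vertex outside $K$ meets edges of both colors, and
2. every connected component with an edge meets $K$.

It has *defect at most $d$* relative to $K$ if it is $(K\cup K')$-anchored for some set $K'$ of at most $d$ vertices. A polynomial has either property if all its monomials do. The set $K'$ may depend on the monomial.

Lemmas 5 and 6 of Section V, with $T=5t$, show the following for $|K|\le3t$ and $\deg P\le t$:
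$$\big|\|FP\|^2-\|P\|^2\big|\le\beta\|P\|^2\quad\text{if $P$ is $K$-anchored},\tag{10}$$
$$\|FP\|\le\sqrt2\,t^d\|P\|\quad\text{if $P$ has defect at most $d$ relative to $K$}.\tag{11}$$

Call a monomial a *forest* if its graph has no cycle, where two parallel edges of any colors count as a cycle. Let $\mathcal G$ be the span of the forests, and let $\Phi$ be the projection onto it.

A forest is anchored at the support of its charge. Indeed, a non-isolated vertex of charge zero meets both colors, and every tree has a leaf, whose charge is $\pm1$. Applying (10) to each charge shows that $\mathcal G$ satisfies the first hypothesis of Lemma 2.

Put $L_U=Z$, $L_{U^*}=W^T$, $L_{U^T}=Z^T$ and $L_{\overline U}=W$. For a query type $O$, write
$$L=L_O,\qquad L'=L_{O^{-1}},\qquad A=\Phi L\Phi,\qquad A'=\Phi L'\Phi .$$
Following the form of the path-recording oracle in [9], define
$$S_O=L(I-L'L'^*)+(I-LL^*)L'^*,\qquad V_O=A(I-A'A'^*)+(I-AA^*)A'^* .$$
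Direct substitution shows that $(S_O)$ is covariant.

Conjugating $U$ corresponds to exchanging the two colors. Transposing it corresponds to exchanging left and right, together with $a\leftrightarrow b$ and $g\leftrightarrow h$. The definitions of $J$ and $\mathcal G$ respect both symmetries. Hence we write the proofs for $O=U$, and the conclusions hold for all four types. For $\psi=(\psi_x)\in\mathbb C^N\otimes\mathcal F$ we then have
$$(L\psi)_y=N^{-1/2}\sum_xz_{xy}\psi_x,\qquad(L'^*\psi)_y=N^{-1/2}\sum_x\partial_{w_{xy}}\psi_x .$$
All operator norms in this section refer to inputs of degree less than $t$.

**Lemma 3.** *We have $\|L^*L-I\|\le t/N$. Both $(I-\Phi)L\Phi$ and $J(I-\Phi)L\Phi$ have norm $O(t/\sqrt N)$.*

*Proof.* Commuting derivatives past variables gives
$$\|L\psi\|^2-\|\psi\|^2=\frac1N\sum_{x,x',y}\langle\partial_{z_{xy}}\psi_{x'},\partial_{z_{x'y}}\psi_x\rangle .$$
Cauchy–Schwarz and (5) prove the first bound.

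A new edge $(x,y)$ closes a cycle only if $y$ is already in use. So, in the basis of normalized monomials, $(I-\Phi)L\Phi$ has at most $t$ nonzero entries in each column. It has at most $t$ in each row, one for each edge that can be removed. Each entry is at most $\sqrt{2/N}$, and Schur's test applies.

Finally, a monomial of charge $\kappa$ in the $y$-th coordinate of $L\Phi\psi$ is anchored at $\operatorname{supp}\kappa\cup\{y\}$. By (10), applying $J$ costs at most a factor $\sqrt2$. ∎

By polar decomposition, $L$ and $L'$ are within $O(t/N)$ of isometries. For exact isometries, the two summands of $S_O$ are contractions with orthogonal ranges and orthogonal initial spaces. Also $L^*$ and $L'^*$ preserve forests, because they delete edges. Lemma 3 therefore gives
$$\|S_O\|\le1+O(t/N),\qquad\|V_O-S_O\Phi\|=O(t/\sqrt N),\qquad\|A'^*A'-\Phi\|=O(t^2/N).\tag{12}$$

It remains to compare $JV_U$ with $UJ$. On $\mathbb C^N\otimes L^2(\Omega)$, let $E_g$ be the projection that keeps, in coordinate $i$, the characters in which $g_i$ has nonzero exponent. Define $E_h$ likewise, and put
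$$E=D_1^*HE_gHD_1 .$$
Thus $E$ selects the part of a query that reaches $D_2$ at an index already in use.

### B. Study of the projection $E$

**Lemma 4.** *For $\psi\in\mathbb C^N\otimes\mathcal G$ of degree less than $t$,*
$$\|EJ\psi\|^2\le2t^7\Big(\|L'^*\psi\|^2+\frac{3t}N\|\psi\|^2\Big).$$

*Proof.* Write $\delta_v$ for the unit charge at a vertex $v$. Split $\psi$ into pieces indexed by $\kappa$, where in the piece $\kappa$ the coordinate $\psi_x$ has charge $\kappa-\delta_x$ for every $x$. The pieces stay orthogonal under $E_gHD_1J$, since they carry different characters of $a,b$. They also stay orthogonal under $L'^*$, since $(L'^*\psi)_y$ has charge $\kappa+\delta_y$. So we fix $\kappa$.

Put $\phi_i=\sum_xH_{ix}\psi_x$. The part of $F\phi_i$ involving a given variable has norm at most that of the corresponding derivative. Hence
$$\|EJ\psi\|^2\le\sum_i\big(\|\partial_{\tilde g_i}F\phi_i\|^2+\|\partial_{g_i}F\phi_i\|^2\big).\tag{13}$$
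By the chain rule,
$$\partial_{\tilde g_i}F\phi_i=\sum_j\tilde h_jF\theta_{ij},\qquad\theta_{ij}=\sum_{x,x',y}H_{ix}B_{x'y}(i,j)\,\partial_{w_{x'y}}\psi_x .$$
The term indexed by $(x,x',y)$ consists of forests of charge $\kappa-\delta_x+\delta_{x'}+\delta_y$. So $\theta_{ij}$ has defect at most $3$ relative to $\operatorname{supp}\kappa$. By (5) and (11), the first part of (13) is at most $2t^7\sum_{i,j}\|\theta_{ij}\|^2$.

Parseval's identity in $j$ gives
$$\sum_{i,j}\|\theta_{ij}\|^2=\frac1{N^2}\sum_{i,y}\Big\|\sum_{x,x'}(-1)^{i\cdot(x+x')}\partial_{w_{x'y}}\psi_x\Big\|^2 .$$
The terms with $x=x'$ add up to $\sqrt N(L'^*\psi)_y$. Every other term has its own charge, so it is orthogonal to all the rest. By (5),
$$\sum_{i,j}\|\theta_{ij}\|^2\le\|L'^*\psi\|^2+\frac tN\|\psi\|^2 .$$

The second part of (13) is treated in the same way, with $z$ in place of $w$. The charge is now $\kappa-\delta_x-\delta_{x'}-\delta_y$, and it is shared by at most two pairs $(x,x')$. The corresponding sum is therefore at most $2t\|\psi\|^2/N$. ∎

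### C. Proof of Theorem 2(ii)

Write $\approx$ between operators that differ by $O(t^4/\sqrt N)$ on vectors of $\mathbb C^N\otimes\mathcal G$ of degree less than $t$.

Multiplying by $g_ih_j$ and then applying $\Pi$ keeps exactly the terms in which $i$ and $j$ were unused. By (3), this gives the identity
$$JL=D_4HD_3(I-E_h)HD_2(I-E_g)HD_1J.\tag{14}$$
Expand a vector $D_2(I-E_g)HD_1J\psi$ in characters. The coefficient of each character is a vector of $\mathbb C^N$ supported on the at most $t$ indices $i$ for which $g_i$ occurs. For that character, $E_h$ keeps at most $t$ coordinates. A $t\times t$ submatrix of $H$ has norm at most $t/\sqrt N$, so we may drop the factor $I-E_h$ from (14). With Lemma 3, this yields
$$JA\approx JL\approx U(I-E)J.\tag{15}$$

The version of (14) for $U^*$ shows that $JL'$ has the left factor $D_1^*HD_2^*(I-E_g)$. The range of $D_2^*(I-E_g)$ lies in that of $E_g$. Hence $(I-E)JL'=0$, and Lemma 3 gives $(I-E)JA'A'^*\approx0$.

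On the other hand, $L'^*$ agrees with $A'^*$ on forests, and $A'^*(I-A'A'^*)$ has norm $O(t^2/N)$ by (12). Lemma 4 then gives $EJ(I-A'A'^*)\approx0$. Combining the two estimates,
$$JA'A'^*\approx EJ.\tag{16}$$

Let $E'$ be the projection that plays the role of $E$ for $U^*$. The corresponding versions of (15) and (16) are
$$JA'\approx U^*(I-E')J,\qquad JAA^*\approx E'J .$$
For the two summands of $V_U$ we obtain
$$JA(I-A'A'^*)\approx U(I-E)J(I-A'A'^*)\approx U(I-E)J,$$
$$J(I-AA^*)A'^*\approx(I-E')JA'^*\approx UJA'A'^*\approx UEJ .$$
Adding them gives $JV_U\approx UJ$. In view of (12), Lemma 2 applies with $\alpha=O(t^4/\sqrt N)$. The advantage is $O(t^{11}/\sqrt N)$. ∎

### D. Proof of Theorem 2(i)

Now $U=U_3$ and $Fz_{xy}=\gamma_{x+y}$. Take $S_U=Z$. It is covariant, and it has norm at most $1+t/N$ by the first computation in Lemma 3.

A monomial in $z$ determines three multisets: its left ends $x$, its right ends $y$, and its edge sums $x+y$. Call it *rigid* if its edge sums are distinct and no other monomial has the same three multisets. Let $\mathcal G$ be the span of the rigid monomials. The $\gamma_s$ are orthonormal linear forms, so $\widehat F$ is an isometry on $\mathcal G$.

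Let $m$ be rigid of degree less than $t$, with set of left ends $X$ and set of edge sums $\Sigma$. Call $(x,y)$ *bad* for $m$ if $y\in(X\cup\{x\})+\Sigma$. For each $x$, at most $t^2$ values of $y$ are bad.

If $(x,y)$ is not bad, then $z_{xy}m$ is rigid. First, $x+y\notin\Sigma$. Second, any monomial with the same multisets has an edge $(x',y)$ with $x'\in X\cup\{x\}$. Its sum is not in $\Sigma$, so it equals $x+y$ and $x'=x$. The remaining edges then form $m$, by the rigidity of $m$.

On $\mathbb C^N\otimes\mathcal G$ write $Z=V_U+R$, where $R$ collects the bad terms. Then $V_U$ preserves this space, and
$$(R\psi)_y=\sum_xz_{xy}\phi_{xy},\qquad\phi_{xy}\in\mathcal G,\qquad\sum_{x,y}\|\phi_{xy}\|^2\le\frac{t^2}N\|\psi\|^2 .$$
For a fixed $y$ and a fixed charge, at most $t$ values of $x$ contribute. By (5), multiplication by $z_{xy}$ or by $\gamma_{x+y}$ has norm at most $\sqrt t$. Cauchy–Schwarz gives $\|R\|,\|\widehat FR\|\le t^2/\sqrt N$.

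As in (14), formula (4) gives $JZ=D_3HD_2(I-E_g)HD_1J$. All exponents of $a$ are now nonnegative. So in $D_1J\psi$ the coefficient of each character is supported on the at most $t$ indices $x$ for which $a_x$ occurs. The submatrix bound used for (15) gives $\|E_gHD_1J\|\le t/\sqrt N$.

Hence $\|JV_U-UJ\|\le2t^2/\sqrt N$. Lemma 2 applies with $\alpha=2t^2/\sqrt N$ and $\beta=0$. ∎

### E. Proof of Theorem 3

The matrix (2) has the form $U_rH$, and the fixed factor $H$ can be absorbed into the algorithm. Each strong query can be carried out with a constant number of queries to each $f_{k_j}$. So, for a polynomial-time algorithm, replacing the $r$ functions one at a time by uniformly random functions changes the acceptance probability negligibly. The phases are then independent uniform $N$-th roots of unity, and Theorem 2 proves sufficiency.

For necessity, it is enough to attack $U_2$ with forward queries and $U_3$ with strong queries, because an algorithm can supply missing rounds itself. Put $\Lambda_s=\operatorname{diag}((-1)^{s\cdot x})$.

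For $U=U_2$ and $s\ne0$, the vectors $U|0\rangle$ and $\Lambda_sU|s\rangle$ agree up to a phase. A swap test accepts them with probability $1$. For a Haar unitary it accepts with probability $1/2+O(1/N)$.

For $U=U_3$, put $Q_s=\Lambda_sU^*\Lambda_sU$. The matrix $X_s=H\Lambda_sH$ is translation by $s$, so
$$(HD_1)\,Q_s\,(HD_1)^*=X_sD_2^*X_sD_2$$
is diagonal. Fix distinct nonzero $s,s'$. The commutator $C=Q_sQ_{s'}Q_s^*Q_{s'}^*$ is then the identity, and it can be applied with eight queries to $U$ and $U^*$.

For a Haar unitary, write $\Lambda'_s=U^*\Lambda_sU$. Then
$$\operatorname{Tr}C=\operatorname{Tr}\big(\Lambda_{s+s'}\Lambda'_s\Lambda_{s'}\Lambda'_{s+s'}\Lambda_s\Lambda'_{s'}\big).$$
This is an alternating product of traceless matrices from a fixed family and its Haar conjugate. By asymptotic freeness [14], [5], $N^{-1}\operatorname{Tr}C\to0$ in probability.

Apply $C$ to half of a maximally entangled state and test whether the state is unchanged. The test accepts with probability $|N^{-1}\operatorname{Tr}C|^2$, so it separates the two cases. ∎

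## V. Appendix: two lemmas

Here $F$ is the map for $r=4$. Fix $T$ with $T^{11}\le\sqrt N$. Let $\eta_s$ be the supremum of $|\|FP\|^2-1|$ over all $K$ and all $K$-anchored homogeneous $P$ with
$$\|P\|=1,\qquad\deg P\le s,\qquad|K|+2\deg P\le T .$$
Clearly $\eta_0=0$. The map $F$ sends different degrees to orthogonal subspaces, so the bounds below extend to inhomogeneous polynomials.

We use one observation repeatedly. If edges are deleted from or added to a $K$-anchored monomial, the result is anchored at the union of $K$ and the ends of those edges.

**Lemma 5.** *Let $P$ be homogeneous of degree $s$, with defect at most $d$ relative to $K$, where $|K|+2s\le T$. Then*
$$\|FP\|^2\le(1+\eta_s)\max(s,1)^{2d}\,\|P\|^2 .$$

*Proof.* The adjoint of multiplication by $Fz_e$ is
$$(Fz_e)^*=\sum_{i,j}B_e(i,j)\,\partial_{g_i}\partial_{h_j},\tag{17}$$
and similarly for $Fw_e$. Let $Q$ have degree at most $s$ in $(g,\tilde g)$ and at most $s$ in $(h,\tilde h)$. The $B_e$ form an orthonormal basis, so summing over all variables $v$ of $\mathcal F$ gives
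$$\sum_v\|(Fv)^*Q\|^2=\sum_{i,j}\big(\|\partial_{g_i}\partial_{h_j}Q\|^2+\|\partial_{\tilde g_i}\partial_{\tilde h_j}Q\|^2\big)\le s^2\|Q\|^2 .$$
By duality, if $\deg P_v<s$ for all $v$, then
$$\Big\|F\Big(\sum_vvP_v\Big)\Big\|^2\le s^2\sum_v\|FP_v\|^2.\tag{18}$$

Put $k=\min(d,s)$. In each monomial of $P$, choose an ordered list of $k$ edges covering all non-isolated vertices of its set $K'$. Grouping the monomials by this list gives
$$P=\sum_{\mathbf v}v_1\cdots v_kP_{\mathbf v},\qquad\sum_{\mathbf v}\|P_{\mathbf v}\|^2\le\|P\|^2 .$$
Each $P_{\mathbf v}$ has degree $s-k$. It is anchored at the union of $K$ and the ends of $v_1,\dots,v_k$, a set of at most $|K|+2k$ vertices. So $\|FP_{\mathbf v}\|^2\le(1+\eta_s)\|P_{\mathbf v}\|^2$. Applying (18) $k$ times finishes the proof. ∎

**Lemma 6.** *For $0\le s\le T/2$ we have $\eta_s\le sT^{10}/\sqrt N$.*

*Proof.* We use induction on $s$. Let $s\ge1$, so that $\eta_{s-1}\le1$. Fix $K$ with $|K|+2s\le T$, and consider the Hermitian form
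$$\Delta(Q,P)=\langle FQ,FP\rangle-\langle Q,P\rangle$$
on the finite-dimensional space of $K$-anchored homogeneous polynomials of degree $s$. Let $P$ be a unit eigenvector, with eigenvalue $\lambda$. It suffices to prove $|\lambda|\le\eta_{s-1}+T^{10}/\sqrt N$.

*An identity for $\lambda$.* Let $\mathcal V$ be the set of variables whose edge meets $K$, so $|\mathcal V|\le2TN$. Put $Q=\sum_{v\in\mathcal V}v\,\partial_vP$. This multiplies each monomial of $P$ by its number of edges meeting $K$. By condition 2 of Definition 1, that number is at least one. Thus $Q$ is $K$-anchored and
$$\nu:=\langle Q,P\rangle=\sum_{v\in\mathcal V}\|\partial_vP\|^2\ge1 .$$

By (17), the chain rule and the orthonormality of the $B_e$,
$$(Fv)^*FP=F\partial_vP+FY_vP .$$
Here, for $v=z_e$,
$$Y_vP=\sum_{f,f'}\xi_{eff'}\,\partial_{z_f}\partial_{z_{f'}}P,$$
where $\xi_{eff'}$ is the linear form in $z$ determined by
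$$F\xi_{eff'}=\sum_{i,j}(B_{f'}B_e^TB_f)(i,j)\,g_ih_j .$$
The definition for $v=w_e$ is the same with the colors exchanged. Since $\Delta(Q,P)=\lambda\nu$, we obtain
$$\lambda\nu=\sum_{v\in\mathcal V}\Delta(\partial_vP,\partial_vP)+\sum_{v\in\mathcal V}\langle F\partial_vP,FY_vP\rangle.\tag{19}$$

*The size of $Y_vP$.* The matrix $B_{f'}B_e^TB_f$ is $N^{-3/2}$ times an orthogonal matrix, so $\|\xi_{eff'}\|=1/N$.

Let $v=z_e$, and write $P=\sum_m mP_m$, where $m$ runs over the monomials in $w$ and $P_m$ is a polynomial in $z$. This decomposition is orthogonal, and $Y_v$ acts on each $P_m$ separately. By condition 1 of Definition 1, every edge occurring in $P_m$ has each of its ends in $K$ or on an edge of $m$. There are at most $T$ such vertices, so at most $T^4$ pairs $(f,f')$ contribute. By (5) and Cauchy–Schwarz,
$$\|Y_vP_m\|\le\frac{\sqrt s}N\sum_{f,f'}\|\partial_{z_f}\partial_{z_{f'}}P_m\|\le\frac{s^{3/2}T^2}N\|P_m\| .$$
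The same argument applies to $v=w_e$. Since $s\le T/2$,
$$\sum_{v\in\mathcal V}\|Y_vP\|^2\le2TN\cdot\frac{s^3T^4}{N^2}\le\frac{T^8}N.\tag{20}$$

*The induction step.* The polynomial $\partial_vP$ has degree $s-1$ and is anchored at the union of $K$ and the ends of $v$. So the first sum in (19) has modulus at most $\eta_{s-1}\nu$, and $\|F\partial_vP\|\le\sqrt2\|\partial_vP\|$.

A monomial of $Y_vP$ arises from a monomial of $P$ by deleting two edges and adding one. So $Y_vP$ has degree $s-1$ and defect at most $6$ relative to $K$. Lemma 5 gives $\|FY_vP\|\le\sqrt2\,s^6\|Y_vP\|$.

By (19), (20) and Cauchy–Schwarz,
$$|\lambda|\nu\le\eta_{s-1}\nu+2s^6T^4\sqrt{\nu/N}.$$
Dividing by $\nu\ge1$ and using $2s^6\le T^6$ completes the induction. ∎

## VI. Conclusion

We have shown that three diagonal matrices of random codewords, separated by Hadamard transforms, imitate a Haar unitary under adaptive queries, and that four do so under strong queries. This proves the phase–Hadamard conjecture of Ji, Liu and Song with the least possible number of rounds in both cases. Two questions remain.

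1. We have not optimized the powers of $t$ in Theorem 2. Is $U_4$ secure against $o(\sqrt N)$ strong queries? Theorem 4 shows that relative-error estimates stop at order $N^{1/3}$, but the permanent used there does not obviously give a query algorithm.

2. Our proofs require $q>2t$. The alphabet $q=2$ cannot work, since $U_r$ is then real. Does a fixed alphabet such as $q=3$ suffice with the same number of rounds?

## References

[1] B. Babadi and V. Tarokh, Spectral distribution of random matrices from binary linear block codes, *IEEE Trans. Inf. Theory* 57 (2011).

[2] C. H. Chan, E. Kung and M. Xiong, Random matrices from linear codes and Wigner's semicircle law, arXiv:1808.09129.

[3] C.-F. Chen, A. Bouland, F. Brandão, J. Docter, P. Hayden and M. Xu, Efficient unitary designs and pseudorandom unitaries from permutations, preprint, 2024.

[4] B. Collins and P. Śniady, Integration with respect to the Haar measure on unitary, orthogonal and symplectic group, *Comm. Math. Phys.* 264 (2006).

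[5] F. Hiai and D. Petz, Asymptotic freeness almost everywhere for random matrices, *Acta Sci. Math. (Szeged)* 66 (2000).

[6] Z. Ji, Y.-K. Liu and F. Song, Pseudorandom quantum states, *CRYPTO* 2018.

[7] C. K. Law, Quantum entanglement as an interpretation of bosonic character in composite two-particle systems, *Phys. Rev. A* 71 (2005).

[8] C. Lu, M. Qin, F. Song, P. Yao and M. Zhao, Parallel Kac's walk generates PRU, preprint, 2025.

[9] F. Ma and H.-Y. Huang, How to construct random unitaries, *STOC* 2025.

[10] T. Metger, A. Poremba, M. Sinha and H. Yuen, Simple constructions of linear-depth $t$-designs and pseudorandom unitaries, *FOCS* 2024.

[11] Y. Nakata, C. Hirche, M. Koashi and A. Winter, Efficient quantum pseudorandomness with nearly time-independent Hamiltonian dynamics, *Phys. Rev. X* 7 (2017).

[12] Y. Nakata, C. Hirche, C. Morgan and A. Winter, Unitary 2-designs from random $X$- and $Z$-diagonal unitaries, *J. Math. Phys.* 58 (2017).

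[13] T. Schuster, F. Ma, A. Lombardi, F. Brandão and H.-Y. Huang, Strong random unitaries and fast scrambling, preprint, 2025.

[14] D. Voiculescu, Limit laws for random matrices and free products, *Invent. Math.* 104 (1991).

[15] J. Xia and M. Xiong, On a question of Babadi and Tarokh, arXiv:1307.3741.

[16] M. Zhandry, How to construct quantum random functions, *FOCS* 2012.

[17] M. Zhandry, How to record quantum queries, and applications to quantum indifferentiability, *CRYPTO* 2019.
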